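# Negatively curved translating solitons in slabs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complete embedded translating solitons in $\mathbb R^3$ that lie in a slab, have finite genus and finite entropy, and have negative Gauss curvature. They are parametrized by the families of $n\ge3$ parallel vertical planes, repetitions allowed, whose two outer gaps are at least $\pi$ and whose other gaps are less than $\pi$. Each soliton is a disk of entropy $n$ that is asymptotic to the given planes and winds between them like a helicoid. We also prove that these surfaces, the tilted grim reapers and the $\Delta$-wings are the only simply connected embedded solitons of finite width and entropy with two wings of grim reaper type. No symmetry and no fixed bound on the entropy are assumed.

## 1. Introduction

An oriented surface $\Sigma$ immersed in $\mathbb R^3$ is a *translating soliton*, or *translator*, if its mean curvature vector satisfies
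$$\vec H=\mathbf e_3^\perp ,$$
so that $\Sigma+t\mathbf e_3$ is a mean curvature flow. We write $N=(N_1,N_2,N_3)$ for its Gauss map, $K$ for its Gauss curvature, and
$$\lambda(\Sigma)=\sup_{p_0\in\mathbb R^3,\ t>0}\frac1{4\pi t}\int_\Sigma e^{-|p-p_0|^2/4t}$$
for its entropy.

**Definition 1.1.** Let $\mathcal C$ be the class of complete, connected, embedded, nonplanar translators of finite genus and finite entropy that lie in some slab $\{|x|<C\}$.

Gama, Martín and Møller [GMM22] began the structure theory of this class. For large $t$, the components of $\Sigma\cap\{|y|>t\}$ are called *wings*. Each is either a graph over the $(y,z)$-plane (*planar type*) or a bi-graph (*grim reaper type*). They used the wings to show that $\lambda(\Sigma)$ is an integer. They also proved that a simply connected $\Sigma\in\mathcal C$ of entropy $3$ containing a vertical line is one of the pitchforks of Hoffman, Martín and White [HMW22].

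Other classification theorems cover vertical graphs [Wan11, SX20, HIMW19], entropy less than $3$ [Chi20, GMM26], semigraphical translators [MSTW24], and certain disks in half-slabs [GMM25]. Every member of $\mathcal C$ appearing in these classifications has entropy at most $3$. The $\Delta$-wings have $K>0$, the tilted grim reapers have $K\equiv0$, and the pitchforks have $K<0$. We determine all members of $\mathcal C$ with $K<0$, and find that every integer entropy $n\geq 3$ occurs.

**Definition 1.2.** A tuple $a=(a_1,\dots,a_n)$ with $n\ge3$ is *admissible* if its gaps $w_j=a_{j+1}-a_j$ satisfy
$$w_1\ge\pi,\qquad w_{n-1}\ge\pi,\qquad 0\le w_j<\pi\quad\text{for }1<j<n-1 .$$

**Theorem 1.3 (Existence).** *For every admissible $a$ there is a simply connected $\Sigma_a\in\mathcal C$ with the following properties.*

1. *$\lambda(\Sigma_a)=n$, and $\Sigma_a-t\mathbf e_3$ converges as $t\to+\infty$ to the planes $\{x=a_j\}$, counted with multiplicity.*
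2. *$\Sigma_a$ lies in $\{a_1<x<a_n\}$ and has exactly two wings of grim reaper type.*
3. *$K<0$, and the Gauss map lifts to a diffeomorphism onto a lune in the universal cover of $\mathbb S^2\setminus\{\pm\mathbf e_1\}$, of angle*
$$(n-3)\pi+\arcsin\frac{\pi}{w_1}+\arcsin\frac{\pi}{w_{n-1}} .$$

We call $\Sigma_a$ a *corkscrew*.

**Theorem 1.4 (Classification).** *For $\Sigma\in\mathcal C$ the following are equivalent.*

(a) *$K$ vanishes nowhere, or vanishes identically.*

(b) *$\Sigma$ is simply connected and has exactly two wings of grim reaper type.*

(c) *$\Sigma$ is a tilted grim reaper, a $\Delta$-wing, or a corkscrew $\Sigma_a$, up to translations parallel to the slab and the reflection $y\mapsto-y$.*

*In particular, up to these motions, a negatively curved $\Sigma\in\mathcal C$ is determined by its limit planes.*

The pitchforks are the case $n=3$, $w_1=w_2$. For $n\ge4$ the Gauss image lies in no hemisphere, so the corkscrew is not a graph in any direction. The entropy of a graph is bounded in terms of its width [GMM22, Corollary 8.6]. The tuple $(-\pi,0,\dots,0,\pi)$ shows that disks behave differently.

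**Corollary 1.5.** *A slab of width $2\pi$ contains complete embedded translating disks of every entropy $n\ge3$. The limit planes of such a disk can have arbitrarily large multiplicity. No narrower slab contains a negatively curved member of $\mathcal C$.*

Two is the least possible number of grim reaper type wings in $\mathcal C$. The restriction in (b) is needed, since the prongs of [HMW24] are disks with four such wings. Disks with more than two are not classified here.

The main tool is a map $\Lambda$ which records, at each point, the tangent grim reaper parallel to the slab. The translator equation forces its Jacobian to have a sign (Section 3). For a disk with two grim reaper type wings, $\Lambda$ embeds the surface in an explicit curvilinear polygon, and admissibility says that this polygon has positive width. In the Gauss parametrization the coordinate $x$ solves a scalar elliptic equation. Its comparison principle gives uniqueness (Section 7), and a Dirichlet problem with step data gives existence (Sections 5 and 6).

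Several ideas come from earlier work. Comparing surfaces at points with equal normals goes back to Alexandrov [Ale56], and was used for translators in [HMW22, MSTW24]. Comparison with a family of tangent solutions underlies [GM20]. Other Gauss map representations of translators appear in [Lee12, MM22]. The link between downward ends and the heat equation is from [GMM25]. The shape of the examples was suggested by the translating helicoids of [HMW22] and the ancient trombones of [AY21, CSSZ26].

## 2. Preliminaries and background

Write $\Pi(x,y,z)=(y,z)$, and call $Z=\{N_1=0\}\subset\Sigma$ the *fold*. A *grim reaper* will always mean a possibly tilted grim reaper surface over a strip $\{a<x<a'\}$. It is a cylinder, its fold is one ruling, and it lies above that ruling.

**Definition 2.1.** A complete connected immersed translator in a slab $\{|x|<C\}$ is *tame* if it has bounded second fundamental form and:

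- (T1) $|N_1|\to1$ as the intrinsic distance to $Z$ tends to infinity;
- (T2) outside a compact set, $Z$ consists of finitely many divergent arcs, and as $p$ diverges along one of them, the pointed surfaces $\Sigma-p$ converge smoothly to a fixed grim reaper.

**Theorem 2.2 (Gama, Martín, Møller).** *Let $\Sigma\in\mathcal C$.*

(i) *$\Sigma$ is properly embedded and tame. The arcs in* (T2) *correspond to its grim reaper type wings. Along half of them $y\to+\infty$, and along the others $y\to-\infty$.*

(ii) *As $t\to+\infty$, $\Sigma-t\mathbf e_3$ converges to $\lambda(\Sigma)$ planes, counted with multiplicity.*

(iii) *$\Sigma$ has a grim reaper type wing. If $\lambda(\Sigma)<3$, then $\Sigma$ is a grim reaper or a $\Delta$-wing.*

Parts (i) and (ii) collect [GMM22, Sections 6–8] and [GMM25, Theorems A–C]. Part (iii) is [GMM26, Theorems (I) and (III)].

A graph $x=u(y,z)$ is a translator precisely when
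$$\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}+u_z=0 .\tag{2.1}$$

**Lemma 2.3.** *A bounded solution of* (2.1) *on $\{z>\phi(y)\}$, with $\phi$ Lipschitz, tends uniformly to a constant as $z-\phi(y)\to\infty$.*

*Proof.* By [GMM25, Propositions 3.9 and 3.10], $|Du|\le C/\rho$ and $|D^2u|\le C/\rho^2$ at distance $\rho>1$ from the boundary. Hence $|u_z|\le C/\rho^2$. Integrating in $z$ gives a uniform limit, which is independent of $y$ by the gradient bound. ∎

**Lemma 2.4.** *Let $u$ be a bounded solution of* (2.1) *on $\{z\le z_0\}$, with $Du\to0$ at infinity and $u(y,z_0)\to a^\pm$ as $y\to\pm\infty$. Put*
$$t=z_0-z,\qquad \xi=\frac y{2\sqrt t},\qquad E(\xi)=a^-+\frac{a^+-a^-}{\sqrt\pi}\int_{-\infty}^\xi e^{-v^2}dv .$$
*Then $u-E(\xi)\to0$ at infinity. If $t\to\infty$ with $\xi$ bounded, then*
$$2\sqrt t\,u_y-E'(\xi)\to0,\qquad 2t\,u_z-\xi E'(\xi)\to0 .$$

*Proof.* Take $z_0=0$ and set $U_k(y,z,t)=u(ky,kz-k^2t)$ for $t\ge z/k$. Then $U_k/k$ is a graphical mean curvature flow with uniformly bounded gradient. So $U_k$ is a bounded solution of a uniformly parabolic equation, whose coefficients converge smoothly on $\{t>0\}$ to those of the heat equation as $k\to\infty$.

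A subsequence therefore converges smoothly on $\{t>0\}$ to a bounded caloric function. It is independent of $z$, because $\partial_zU_k=-\partial_tU_k/k$. Near $(y_0,0,0)$ with $\pm y_0>0$, the functions
$$\varepsilon+C\big((y-y_0)^2+z^2+5t\big)$$
are barriers for $|U_k-a^\pm|$. Thus the convergence is uniform up to $t=0$ away from $y=0$, and the limit is $E(\xi)$. Both assertions follow. ∎

## 3. Structure of the Gauss map

Let $X$ be an immersed translator with $N\ne\pm\mathbf e_1$. Write
$$N=(\sin\theta,\ \cos\theta\cos\psi,\ \cos\theta\sin\psi),\qquad|\theta|<\pi/2 .$$
Throughout, $s=\sin\psi$ and $d=\pi/2-|\theta|$. Put
$$\mathbf n=(0,\cos\psi,\sin\psi),\qquad \mathbf t=(0,-\sin\psi,\cos\psi),\qquad \nu=\cos\theta\,\mathbf e_1-\sin\theta\,\mathbf n ,$$
and orient the surface by the orthonormal frame $(\nu,\mathbf t)$. Since $\nabla x=\cos\theta\,\nu$,
$$dX=(\mathbf e_1-\tan\theta\,\mathbf n)\,dx+\mathbf t\,\frac{*dx}{\cos\theta}.\tag{3.1}$$

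**Lemma 3.1.** *With $f(\theta)=\cos\theta$ we have*
$$d\theta+s\,dx=f\,{*d\psi},\qquad d\Big(\frac{*dx}f\Big)=\frac{f'}f\,dx\wedge d\psi .\tag{3.2}$$
*Conversely, let $(\theta,\psi,x)$ solve* (3.2) *on a simply connected Riemann surface, with $|\theta|<\pi/2$ and $dx\neq0$. Then* (3.1) *defines a conformally immersed translator with Gauss map $N$.*

*Proof.* We have $dN=\nu\,d\theta+\cos\theta\,\mathbf t\,d\psi$. The two components of the first equation say that $dN$ is symmetric and that $\operatorname{div}N=-N_3$. The latter is the translator equation.

Now take the exterior derivative of the right side of (3.1). Its $\mathbf t$-component vanishes exactly when the second equation holds. Its $\mathbf n$-component is a multiple of $d\theta\wedge dx+\cos\theta\,d\psi\wedge*dx$, which vanishes by the first equation. ∎

We will also use (3.2) for other positive even functions $f$. In all cases it gives
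$$d{*dx}=-\frac{f'}fs\,dx\wedge*dx,\qquad d(f\,{*d\psi})=\cos\psi\,d\psi\wedge dx .\tag{3.3}$$

**Remark 3.2.** By (3.3), $x$ and $\psi$ solve linear elliptic equations with no zeroth order term. Unless they are constant, their critical points are isolated, and at least four arcs of the level set leave each one. On an open disk, level sets contain no loops. Suppose that $\{x>c\}$ and $\{x<c\}$ are connected for all but finitely many $c$. Then they are connected for all $c$, so every level set of $x$ is a single regular curve.

On a translator, (3.1) and (3.3) show that $e^z{*dx}$ is closed. On a disk write $e^z{*dx}=dx^*$ and $F=(x,x^*)$. The induced metric is
$$\frac{dx^2+e^{-2z}(dx^*)^2}{\cos^2\theta}.\tag{3.4}$$
If the level sets of $x$ are connected, then $F$ is an embedding into the plane.

Define
$$b=\theta+x\sin\psi,\qquad\Lambda=(\psi,b).$$
This map is constant on a grim reaper, whose width is then $\pi/|s|$ and whose plane of symmetry is $\{x=b/s\}$. By (3.2),
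$$d\psi\wedge db=f\,d\psi\wedge*d\psi\ \ge0 .\tag{3.5}$$

**The equation in the coordinates $(\psi,b)$.** Given $x(\psi,b)$, put $\theta=b-xs$ and $L=\partial_\psi+x\cos\psi\,\partial_b$. The first equation in (3.2) defines the conformal structure. The second becomes
$$\partial_\psi\Big(\frac{Lx}f\Big)+\partial_b\Big(fx_b+x\cos\psi\,\frac{Lx}f\Big)+\frac{f'}fs\Big(fx_b^2+\frac{(Lx)^2}f\Big)=0 .\tag{3.6}$$

**The equation in the coordinates $(\theta,\psi)$.** Given $x(\theta,\psi)$ with $D:=b_\theta=1+sx_\theta\neq0$, the first equation in (3.2) gives
$$\frac{*dx}f=\frac{x_\psi}{f^2}\,d\theta+Q\,d\psi,\qquad Q=\frac{sx_\psi^2/f^2-x_\theta}D .\tag{3.7}$$
The second reads $Q_\theta=x_{\psi\psi}/f^2+f'x_\theta/f$. This is $\mathcal E_f[x]=0$, where
$$\mathcal E_f[x]=(f^2+s^2x_\psi^2)x_{\theta\theta}-2sDx_\psi x_{\theta\psi}+D^2x_{\psi\psi}+ff'D\Big(Dx_\theta+\frac{2sx_\psi^2}{f^2}\Big).\tag{3.8}$$
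The principal part has determinant $f^2D^2$, and the coefficients do not involve $x$ itself. Hence the difference of two solutions with $D>0$ obeys the strong maximum principle. The equation and the condition $D>0$ are preserved when $x$ is replaced by any of
$$x(\theta,\pi-\psi),\qquad -x(-\theta,\psi),\qquad x\circ\sigma,\tag{3.9}$$
where $\sigma(\theta,\psi)=(-\theta,\psi+\pi)$ covers the antipodal map.

## 4. Asymptotic behaviour of two-winged translators

**Definition 4.1.** A tame translator is *two-winged* if it is simply connected and there are exactly two arcs in (T2), one with $y\to+\infty$ (the *right wing*) and one with $y\to-\infty$ (the *left wing*).

In this section $\Sigma$ is two-winged, but not necessarily embedded. We choose $N$ to point downwards on the right wing.

**Lemma 4.2.** *For large $R$, the set $\Sigma_R=\{|\Pi|\le R\}$ is a compact disk.*

*Proof.* Every pointed limit of $\Sigma$ at infinity is a plane $\{x=c\}$ or a grim reaper, and $\Pi$ is proper on these surfaces. Hence a path of sufficiently large intrinsic diameter has a projection of length at least $1$. In particular, paths in the $(y,z)$-plane can be lifted until they reach $Z$.

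Where $|\Pi|$ is large, its gradient is bounded away from zero. Indeed, either $|N_1|\ge1/2$, or the point is near $Z$, where the rulings are almost radial. The gradient flow therefore retracts $\Sigma$ onto $\Sigma_R$, which is thus connected and simply connected.

From any point of $\Sigma_R$, some segment of the disk of radius $R$ has a lift that runs into $Z$. Otherwise $\Sigma_R$ would be a graph disjoint from $Z$. So $\Sigma_R$ lies within bounded distance of the compact set $Z\cap\Sigma_R$. ∎

The projections of the two arcs of $Z$ divide the exterior of a large disk into an upper and a lower region. Over each of them $\Sigma$ is a finite union of graphs, called *upper* and *lower sheets*.

Let $J_R=\partial\Sigma_R$, and let $J^\pm$ be its two arcs on which $\pm N_1>0$. A grim reaper lies above its fold. So both arcs, followed from the right wing to the left wing, run counterclockwise in the $(y,z)$-plane, and both begin and end on upper sheets. Number the upper sheets $1,3,5,\dots$ along $J^-$ and $2,4,6,\dots$ along $J^+$. Let $B_m$ be the lower sheet between the upper sheets $m$ and $m+2$.

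By Lemma 2.3, $x$ has a limit $a_j$ on the upper sheet $j$. The right wing converges to a grim reaper over $\{a_1<x<a_2\}$.

The sheet $B_m$ extends to a graph over the exterior of a disk, slit along the positive $z$-axis. Lemma 2.3, applied to the adjacent upper sheets extended below a horizontal line, shows that Lemma 2.4 applies with $a^-=a_m$ and $a^+=a_{m+2}$. Denote the profile by $E_m$. If $a_m\ne a_{m+2}$, we call the region $|\xi|\le M$ a *transition zone*.

Thus, for $M$ large and then $R$ large, $J_R$ splits into two kinds of arcs:

- *Active arcs* lie within distance $M$ of $Z$ or in a transition zone. On them $x$ has nonzero derivative.
- *Flat arcs* are the remaining ones. On each, $(x,\theta)$ is uniformly close to some $(a_j,(-1)^j\pi/2)$.

**Lemma 4.3.** *Suppose that $a_1\le a_3\le\cdots$ and $a_2\le a_4\le\cdots$. Then every level set of $x$ is a single regular curve, so $\psi$ is globally defined. Normalize it so that its limit $\psi_-$ on the right wing lies in $(-\pi,0)$. Then:*

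(i) *$\psi\to(m-1)\pi$ in the transition zone of $B_m$;*

(ii) *the labels of the upper sheets are $1,\dots,n$ for some $n$, and the limit $\psi_+$ on the left wing lies in $((n-3)\pi,(n-2)\pi)$.*

*Proof.* If $c\notin\{a_j\}$ is a value of $x$ and $R$ is large, then $J_R$ crosses $\{x=c\}$ exactly twice, transversally. Remark 3.2 gives the first assertion, so $F$ is an embedding.

Choose finitely many such levels, meeting every transition zone and both halves of each wing. Orient $J_R$ as a boundary, and let $\gamma$ be the angle from $\nu$ to its tangent. At the chosen crossings $\gamma$ is close to a multiple of $\pi$. On the right wing the outer conormal tends to $\mathbf t$. So we may take $\gamma\approx\pi$ there, and $J_R$ leaves along $J^-$ and returns along $J^+$.

The chosen levels cut the plane Jordan curve $F(J_R)$ into simple arcs, each lying in a strip or a half-plane. Apply the theorem of turning tangents to these arcs. It gives $\gamma\approx\pi$ at all crossings on the descending part of $J_R$, and $\gamma\approx2\pi$ at all crossings on the ascending part that follows.

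Let $\varphi$ be the polar angle of $\Pi$, continued along $J^\pm$ from its limit $\psi_-+\pi/2$ on the right wing. The tangent of $J_R$ projects to $-\sin\theta\cos\gamma\,\mathbf n+\sin\gamma\,\mathbf t$, and this vector has direction $\varphi\mp\pi/2$ on $J^\pm$. Hence, at the crossings,
$$\psi\approx\varphi+\tfrac\pi2-\gamma\ \text{ on }J^-,\qquad \psi\approx\varphi-\tfrac{3\pi}2+\gamma\ \text{ on }J^+ .\tag{4.1}$$
In the transition zone of $B_m$ we have $(\varphi,\gamma)\approx(\frac{3\pi}2+(m-1)\pi,\,2\pi)$ for odd $m$, and $(\varphi,\gamma)\approx(\frac{3\pi}2+(m-2)\pi,\,\pi)$ for even $m$. This proves (i).

Let $i$ and $j$ be the last odd and even labels. On the left wing, $\varphi$ tends to $\varphi_0+(i-1)\pi$ along $J^-$ and to $\varphi_0+(j-2)\pi$ along $J^+$, for some $\varphi_0\in(\frac\pi2,\frac{3\pi}2)$. The corresponding values of $\gamma$ are $(3\pi,\pi)$ if $a_i>a_j$, and $(2\pi,0)$ if $a_i<a_j$. The two formulas in (4.1) must agree, so $i=j+1$ in the first case and $j=i+1$ in the second. In both cases $\psi_+=\varphi_0-\frac\pi2+(n-3)\pi$, where $n=\max(i,j)$. ∎

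## 5. A Dirichlet problem on a lune

Fix an admissible tuple $a$, let $w=\min_jw_j$, and set
$$\psi_-=-\arcsin\frac\pi{w_1},\qquad\psi_+=(n-3)\pi+\arcsin\frac\pi{w_{n-1}},\qquad I=(\psi_-,\psi_+).\tag{5.1}$$
Define step functions $g^\pm$ as follows: on $((j-3)\pi,(j-1)\pi)$, put $g^+=a_j$ if $j$ is even and $g^-=a_j$ if $j$ is odd. Let
$$\mathcal R=\{|\theta|<\tfrac\pi2,\ \psi\in I\},\qquad P=\{\psi\in I,\ -\tfrac\pi2+sg^-<b<\tfrac\pi2+sg^+\}.\tag{5.2}$$
Over $((j-2)\pi,(j-1)\pi)$ the width of $P$ is $\pi-w_j|s|$. It is positive on $I$ and tends to zero at $\psi_\pm$.

Let $g$ be the function on $\partial\mathcal R$ that equals $g^\pm$ on $\theta=\pm\pi/2$ and interpolates affinely on the two *edges* $\psi=\psi_\pm$. It jumps from $a_m$ to $a_{m+2}$ at the points
$$v_m=\big((-1)^m\tfrac\pi2,\ (m-1)\pi\big),\qquad1\le m\le n-2 .$$

**Proposition 5.1.** *There is a smooth solution $x:\mathcal R\to[a_1,a_n]$ of $\mathcal E_{\cos}[x]=0$ with $D>0$ such that:*

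(i) *$x\to g$ at boundary points other than the $v_m$, and the limit values of $x$ at $v_m$ lie in $[a_m,a_{m+2}]$;*

(ii) *$\Lambda$ is a diffeomorphism from $\mathcal R$ onto $P$;*

(iii) *$x\circ\sigma\ge x+w$ wherever both sides are defined.*

We regularize by taking $f=(\cos^2\theta+\varepsilon^2)^{1/2}$ on $[-\frac\pi2,\frac\pi2]$. Note that $ff'=-\sin\theta\cos\theta$. The difficulty is to keep the boundary values as $\varepsilon\to0$, since the sides $\theta=\pm\pi/2$ collapse to points of the sphere. Two barriers will do this.

**Lemma 5.2.** *Let $0\le\varepsilon\le1$ and $\theta>0$.*

(i) *Put $\tau=\psi/d$. Suppose that on a subset of $\{|\tau|\le M\}$ a function $B$ satisfies $B_{\psi\psi}=2/d^2$ and $d|\partial B|+d^2|\partial^2B|\le C$. Then for $|\delta|\le1$,*
$$\mathcal E_f[\delta B]=\delta d^{-2}\big(2+O(|\delta|+d^2+\varepsilon^2)\big),$$
*with constants depending only on $M$ and $C$.*

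(ii) *Let $\delta>0$ and $0<r<1/2$. For all small $h$, independently of $\varepsilon$, the function*
$$B=\delta(1-N_3/h)^2-\delta(N_2/r)^4$$
*satisfies $\mathcal E_f[B]>0$ at the points of $\{|N_2|<r,\ 0<N_3<h\}$ where $1+sB_\theta>0$.*

*Proof.* For (i), insert $s=O(d)$, $ff'=O(d)$, $\sin^2d\le f^2\le d^2+\varepsilon^2$ and $D=1+O(\delta)$ in (3.8).

For (ii), let $\nabla^2$ be the Hessian of the round metric $g_0=d\theta^2+\cos^2\theta\,d\psi^2$, and let $Y=D\partial_\psi-sB_\psi\partial_\theta$. Then (3.8) can be written as
$$\mathcal E_f[B]=f^2\nabla^2B(\partial_\theta,\partial_\theta)+\nabla^2B(Y,Y)+2sDB_\psi^2\sin\theta\cos\theta\Big(\frac1{\cos^2\theta}-\frac1{f^2}\Big).$$
The last term is nonnegative. Write $B=\chi(N_3)-\kappa(N_2)$. Since $\nabla^2N_i=-N_ig_0$ and $N_2\kappa'-N_3\chi'\ge0$,
$$\nabla^2B\ge\chi''\,dN_3^2-\kappa''\,dN_2^2 .$$
We compute
$$YN_3=N_2+N_3\kappa'\sin\theta,\qquad YN_2=-N_3(1-\chi'\sin\theta).$$
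So $|YN_3|\ge|N_2|$, and $YN_2$ is bounded independently of $h$. Also $f^2(\partial_\theta N_3)^2\ge N_3^2/2$. Therefore
$$\mathcal E_f[B]\ge\delta h^{-2}(N_2^2+N_3^2)-C(\delta,r)N_2^2,$$
which is positive for small $h$. ∎

*Proof of Proposition 5.1.*

**Step 1: the regularized problem.** Extend $f$ to a smooth even function that is nondecreasing on $[\pi/2,\infty)$ and eventually constant. Define $\mathcal R_\varepsilon$ and $P_\varepsilon$ as in (5.2), shortening $I$ by $\varepsilon$ at each end and replacing $g^\pm$ by their mollifications $g_\varepsilon^\pm$ at scale $\varepsilon$. Prescribe $x=g^\pm_\varepsilon$ on the curved sides of $P_\varepsilon$, and interpolate affinely on its two straight sides.

For bounded $x$, equation (3.6) is uniformly elliptic, in divergence form, with quadratic gradient growth. The maximum principle bounds $x$ by its boundary values, and $P_\varepsilon$ satisfies an exterior sphere condition. The Ladyzhenskaya–Ural'tseva theory [GT, Chapter 15] therefore gives a solution $x=x_\varepsilon$, smooth inside and continuous on $\overline{P_\varepsilon}$. By construction, $(\theta,\psi)$ maps $\partial P_\varepsilon$ bijectively onto $\partial\mathcal R_\varepsilon$.

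We claim that $|\theta|<\pi/2$ inside. Where $s=0$ this holds because $\theta=b$. Where $s\ne0$, (3.2) and (3.3) give
$$\Delta\theta=ff'|\nabla\psi|^2+O(|\nabla\theta|).$$
Since $f'\ge0$ on $[\pi/2,\infty)$, the strong maximum principle excludes an interior maximum $\ge\pi/2$. Minima are treated in the same way.

Next we show by sliding that $(\theta,\psi)$ is injective. Let $\mu$ be the maximum of $x(p')-x(p)$ over pairs with equal $(\theta,\psi)$, and suppose that $\mu>0$. Maximizing pairs are then interior. The functions
$$x^t(\psi,b)=x(\psi,b+ts)-t$$
solve (3.6), and a zero of $x^t-x$ is exactly such a pair with difference $t$. There are no zeros for $t>\mu$, so $x^\mu-x$ does not change sign near a maximizing $p$. By the strong maximum principle it vanishes near $p$. The maximizing points $p$ thus form a nonempty compact open subset of $P_\varepsilon$, which is absurd.

So $\theta$ increases with $b$. The function $\theta_b=-\partial_tx^t|_{t=0}\ge0$ solves the linearized equation, and is therefore positive. We may now regard $x_\varepsilon$ as a solution of $\mathcal E_f[x]=0$ on $\mathcal R_\varepsilon$ with $D>0$. The inclusion $\Lambda(\mathcal R_\varepsilon)\subset P_\varepsilon$ reads
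$$s(x-g_\varepsilon^+)\le\tfrac\pi2-\theta,\qquad s(g_\varepsilon^--x)\le\tfrac\pi2+\theta .\tag{5.3}$$

On the sides $\theta=\pm\pi/2$ we have $x\circ\sigma\ge x+w$. On the edge near $\psi_-$ we have $x=a_2-(\frac\pi2-\theta)/|s|+o(1)$, while (5.3) gives $x\circ\sigma\ge a_3-(\frac\pi2-\theta)/|s|$. The other edge is symmetric. By the maximum principle, $x_\varepsilon\circ\sigma\ge x_\varepsilon+w-o(1)$ on the common domain.

**Step 2: the boundary values persist.** We claim that as $\varepsilon\to0$ and $(\theta,\psi)\to(\pm\frac\pi2,\psi_0)$, all limit values of $x_\varepsilon$ lie between the two one-sided limits of $g^\pm$ at $\psi_0$.

By (3.9) it suffices to prove lower bounds at $\theta=\pi/2$. Where $\sin\psi_0<0$ they follow from (5.3). What remains is the following situation. The step data equal some $A$ on $(0,\pi)$ and are at least $A$ on the adjacent intervals. If an edge lies over $(0,\pi)$, then $x\ge A$ on it. Let $\ell$ be the lower limit of $x_\varepsilon$ as $\varepsilon\to0$ and $(\theta,\psi)$ approaches $\{\frac\pi2\}\times[0,\pi]$. We must show that $\ell\ge A$.

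Suppose $\ell<A$. Choose $M$ with $2/M<(A-\ell)/2$, and then a small $\delta>0$ with $\delta(1+M)^2<(A-\ell)/2$. Fix any $\ell'<\ell$. For small $d_1$ and $\varepsilon$ we have $x_\varepsilon\ge\ell'$ on $\{d\le d_1,\ -Md_1\le\psi\le\pi+Md_1\}$.

If the meridian $\psi=0$ lies in the domain, consider
$$\ell'+\delta\big[(1-\tau)^2-(1+M)^2d/d_1\big]\qquad\text{on }\{-M\le\tau\le1,\ d\le d_1\}.$$
By Lemma 5.2(i) this is a strict subsolution, for a choice of $\delta$ independent of $d_1$ and $\ell'$. It is at most $\ell'$ where $\tau=1$ or $d=d_1$. It lies below $x_\varepsilon$ near the vertex $d=0$. It also lies below $x_\varepsilon$ on $\tau=-M$, because (5.3) gives $x_\varepsilon\ge A-2/M$ for $\tau\le-M$ and $|\psi|$ small.

So it lies below $x_\varepsilon$ throughout. Consequently
$$x_\varepsilon\ge\ell'+\delta/2$$
on the part $\psi\le0$ of a fixed neighbourhood of $(\frac\pi2,0)$. The same holds on the part $\psi\ge\pi$ of a neighbourhood of $(\frac\pi2,\pi)$.

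Now use Lemma 5.2(ii), with $\delta/2$ in place of $\delta$ and with $r$ and $h$ small. On the boundary of $\{0\le\psi\le\pi,\ |N_2|\le r,\ N_3\le h\}$ we have $\ell'+B\le x_\varepsilon$. At an interior maximum of $B-x_\varepsilon$ the gradients would agree, giving $1+sB_\theta>0$ and $\mathcal E_f[B]\le0$. Hence $\ell'+B\le x_\varepsilon$ in this region.

Together these bounds give $\ell\ge\ell'+\delta/2$. This is false for $\ell'$ close to $\ell$, and the claim follows.

**Step 3: the limit.** By Step 2, if $|\theta|\to\pi/2$ along a sequence with $\varepsilon\to0$, then $(\psi,b)$ approaches the corresponding side of $P$. So (3.6) is uniformly elliptic on compact subsets of $P$, and a subsequence of $x_\varepsilon(\psi,b)$ converges smoothly on $P$. The limit has $\theta_b\ge0$, with $\theta_b=1$ on $\psi=0$. As before, $\theta_b>0$.

We must check that the limit $\theta$ tends to $\pm\pi/2$ at the sides of $P$. This is clear where $s=0$. Take a point of the upper side with $\psi\in I$ and $s\ne0$, and let $\theta_0<\pi/2$ be close to $\pi/2$. Near this point $\theta_\varepsilon\ge-\theta_0$ by Step 2. On $\{|\theta_\varepsilon|\le\theta_0\}$, substituting $x=(b-\theta)/s$ in (3.6) gives a uniformly elliptic equation
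$$a^{ij}\theta_{ij}=O(1+|\partial\theta|^2).$$
The standard boundary barrier [GT, §14.1] yields $\theta_\varepsilon\ge\theta_0-C\operatorname{dist}(\cdot,\partial P)$ near the point, with $C$ independent of $\varepsilon$. The lower side is symmetric.

Thus $(\theta,\psi)$ maps $P$ diffeomorphically onto $\mathcal R$, which gives (ii). Property (iii), the inequalities (5.3) and the bounds of Step 2 pass to the limit. Finally, (5.3) forces $x\to g$ on the edges, where the width of $P$ vanishes. ∎

**Lemma 5.3.** *Every level set of this solution is a single regular curve.*

*Proof.* Let $c\in(a_1,a_n)\setminus\{a_j\}$. The set $\{g>c\}$ is an arc of $\partial\mathcal R$. Put
$$\tau_m=\big(\psi-(m-1)\pi\big)/d .\tag{5.4}$$
Near $v_m$, (5.3) gives $x\le a_m+2/M$ if $\tau_m\le-M$, and $x\ge a_{m+2}-2/M$ if $\tau_m\ge M$. Take $M$ large.

One component of $\{x>c\}$ contains all points near the open arc. If the arc ends at $v_m$, it also contains the nearby points with $\tau_m\ge M$. Any other component $U$ can therefore reach $\partial\mathcal R$ only where $x\to c$, or at some $v_m$ within $|\tau_m|\le M$.

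By Lemma 5.2(i) and (3.9), for a fixed small $d_1$ and all small $\delta>0$, the function
$$\delta\big(M^2-\tau_m^2+\log(d_1/d)\big)$$
is a nonnegative strict supersolution on $\{|\tau_m|\le M,\ d\le d_1\}$. It tends to infinity at $v_m$. Comparing and letting $\delta\to0$, we find that on this part of $U$ the function $x$ does not exceed its maximum on $d=d_1$. So $x$ attains a maximum inside $U$, which is impossible.

Hence $\{x>c\}$ is connected, and likewise $\{x<c\}$. Remark 3.2 completes the proof. ∎

## 6. Completeness and embeddedness

By Lemmas 3.1 and 5.3, the solution defines an immersed translator $X:\mathcal R\to\{a_1<x<a_n\}$, which we call $\Sigma_a$. By (3.5),
$$K\,dA=\cos\theta\,d\theta\wedge d\psi=-D^{-1}\cos^2\theta\,d\psi\wedge*d\psi<0 .$$

**Proposition 6.1.** *$\Sigma_a$ is complete and two-winged. It has $n$ upper sheets, with limits $a_1,\dots,a_n$.*

*Proof.* Write $W=1/\cos\theta$.

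**Step 1: for each $\theta_0<\pi/2$, $y\to\pm\infty$ uniformly on $|\theta|\le\theta_0$ as $\psi\to\psi_\mp$.** The two edges are alike, so we treat $\psi_-$. Put
$$\tilde y=y+x\tan\theta\cos\psi,\qquad G=1+sQ=(1+s^2W^2x_\psi^2)/D>0 .$$
By (3.1) and (3.7), on $|\theta|\le\theta_0$,
$$\tilde y_\psi=-G+O(1),\qquad|\tilde y_\theta|\le C\sqrt{DG},\qquad DG\ge1 .$$

Write $\psi=\psi_-+e^{-t}$. Let $\Gamma(t)=e^{-t}\int G\,d\theta$, and let $\bar y(t)$ be the mean of $\tilde y$, both over $|\theta|\le\theta_0$. The integral $\int D\,d\theta$ is at most the width of $P$, which is $O(e^{-t})$. The Cauchy–Schwarz inequality therefore gives
$$\Gamma\ge c>0,\qquad \operatorname{osc}_\theta\tilde y\le C\sqrt\Gamma .$$
Also $\bar y'\ge c\,\Gamma$ for large $t$, so $\bar y\to\infty$.

If $\operatorname{osc}_\theta\tilde y\ge\bar y/2$ for all large $t$, then $\bar y'\ge c\bar y^2$, and $\bar y$ blows up in finite time. Hence $\min_\theta\tilde y\to\infty$ along a sequence. Since $\tilde y_\psi\le C$, the full limit holds.

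In particular, the sets $\{|X|\le C,\ W\le C\}$ are compact.

**Step 2: completeness.** Suppose that some divergent path has finite length. After translations, $X\to0$ and $F\to0$ along it. Since $F$ is an embedding, its image is a simply connected domain that omits $0$. On $\{|X|\le2\}$ the metric is comparable to $W^2|dF|^2$, by (3.4).

Fix a small $\delta>0$. For small $r$, let $\phi$ be a product of cutoff functions of $|X|$ and $|F|/r$, equal to $1$ on $\{|X|\le1,\,|F|\le2r\}$ and supported in $\{|X|\le2,\,|F|\le3r\}$. Its support in $U_r=\{W\le\delta/r\}$ is compact. Because $F$ is injective,
$$\int_{U_r}\big(\phi^2+|\nabla\phi|^2\big)\le C,$$
with $C$ independent of $r$.

Let $\varrho=\operatorname{artanh}(\sin\theta)$, so that $W=\cosh\varrho$. By (3.2), $|d\varrho-*d\psi|\le1$. Since $d\varrho$ vanishes along $\partial U_r$, Stokes' theorem gives
$$\int_{U_r}\phi^2\,d\psi\wedge d\varrho=-2\int_{U_r}\phi\,\psi\,d\phi\wedge d\varrho .$$
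The left side is at least $\int\phi^2(|\nabla\varrho|^2-|\nabla\varrho|)$, and $\psi$ is bounded. Therefore
$$\int_{U_r}\phi^2|\nabla\varrho|^2\le C .\tag{6.1}$$

The path contains an arc crossing the annulus $r\le|F|\le2r$, of length $l(r)\to0$. For at least half of the radii $\rho\in(r,2r)$, this arc has a point with $|F|=\rho$ and $W\le Cl/r$. Follow the circle $|F|=\rho$ from that point. While $W\le\delta/r$, the length travelled is at most $C\delta<1/2$, so we remain in the compact set $U_r\cap\{|X|\le1\}$. The whole circle does not lie in the image of $F$, so $W$ must reach $\delta/r$.

Thus $\varrho$ varies by at least $\log(\delta/Cl)$ on each of these circular arcs. By the Cauchy–Schwarz inequality, the integral in (6.1) is at least $c\log^2(\delta/Cl)$. This tends to infinity as $r\to0$, a contradiction.

**Step 3: the end.** Along divergent sequences, $N$ accumulates only on the two closed meridians $\psi=\psi_\pm$. If the curvature were unbounded, a blow-up would be a nonflat minimal surface with Gauss image in these meridians, which is impossible.

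Hence pointed limits at infinity exist. Each is a plane $\{x=c\}$, or is everywhere tangent to $\mathbf t(\psi_\pm)$ and so is a grim reaper. As $Z=\{\theta=0\}$, Step 1 shows that $\Sigma_a$ is two-winged. By the boundary values on the edges, its wings span $(a_1,a_2)$ and $(a_{n-1},a_n)$.

Let $a_j'$ be the limits on the upper sheets. Each level curve has two ends, and the extreme values $a_1,a_n$ occur at the wings. So the $a'_j$ satisfy the hypothesis of Lemma 4.3. Part (ii) of that lemma shows that there are $n$ upper sheets. Part (i), with Proposition 5.1(i), gives $a'_{m+2}-a'_m\le a_{m+2}-a_m$. Since $a'_j=a_j$ for $j=1,2,n-1,n$, we conclude that $a'=a$. ∎

**Proposition 6.2.** *$\Sigma_a$ is embedded.*

*Proof.* Assume first that $w>0$. For $v\in\mathbb R^3$ with $|v_1|<w$, put
$$\mathcal D_v=\{(p,q):\ p\ne q,\ X(q)-X(p)=v\}.$$
Distinct points with parallel normals differ by a power of $\sigma$. By Proposition 5.1(iii), their $x$-coordinates differ by at least $w$. Hence $\mathcal D_v$ is a regular curve, with tangent direction $T=N(p)\times N(q)$. We will show that a closed curve in $\mathcal D_0$ would persist for distant $v$, and that this is impossible.

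**Step 1: behaviour at infinity.** By Section 4, every limit of divergent translates of the whole of $\Sigma_a$ consists of planes and at most one grim reaper. These have multiplicity one, and their $x$-ranges are at least $w$ apart. For the lower sheets this uses $E_{m+1}-E_m\ge w$.

It follows that $\mathcal D_0$ is compact. Suppose that it is nonempty. Fix a small $\epsilon\in(0,w/2)$ and put $v(t)=(\epsilon,0,t)$. Then $\mathcal D_{v(0)}$ contains a circle.

**Step 2: the circle persists.** The set of $t$ for which $\mathcal D_{v(t)}$ contains a circle is open, by regularity. For bounded $t$, Step 1 shows that the distant points of $\mathcal D_{v(t)}$ lie on a wing, within bounded distance of the fold. There $T$ is almost parallel to the rulings, so $y$ has no critical point along $\mathcal D_{v(t)}$. Looking at the extrema of $y$ on a circle, we see that circles stay in a fixed compact set. By regularity again, the set of such $t$ is closed. So there is a circle $C\subset\mathcal D_{v(t)}$ for every $t$.

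**Step 3: large $t$.** Choose $R$ so large that:

- $\Sigma_R$ contains all double points;
- $J_R$ crosses each level $\{x=a_j-\epsilon\}$, $2\le j\le n$, exactly twice, transversally;
- $|x-a_j|<\epsilon/2$ on the upper sheet $j$ over the ray $\{y=0,\ z\ge R\}$.

Remove $\Sigma_R$ and the preimage of this ray. There remain components $\Omega_0,\dots,\Omega_{n-1}$, containing respectively the right wing, $B_1,\dots,B_{n-2}$, and the left wing. The arc $\{x=a_j-\epsilon\}\cap\Sigma_R$ joins $\Omega_{j-2}$ to $\Omega_{j-1}$.

Let $t$ be large and $(p,q)\in\mathcal D_{v(t)}$. If $p$ lies in $\Sigma_R$ or over the ray, then $q$ lies high on an upper sheet, which is $C^1$-close to a plane $\{x=a_j\}$. Hence $p$ cannot lie over the ray. The part of $\mathcal D_{v(t)}$ with $p\in\Sigma_R$ consists of $n-1$ arcs, close to the level arcs just described.

These arcs connect the $\Omega_i$ in a chain with no cycle. A circle passes through each arc at most once, so $C$ contains none of them. Thus $p\notin\Sigma_R$ along $C$, and $q$ determines $p$. It follows that $q$ traces a *simple* closed curve in the disk $\mathcal R$. By the theorem of turning tangents, $T$ has winding number $\pm1$ along $C$ with respect to the frame $(\nu,\mathbf t)$ at $q$.

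On the other hand, $T$ is defined and nonzero on the whole set $\{(p,q):x(q)-x(p)=\epsilon\}$. In the coordinates $(x(p),x^*(p),x^*(q))$ this is an open subset of $\mathbb R^3$ with nonempty convex sections over an interval. It is therefore simply connected, and the winding number is $0$. This contradiction proves embeddedness when $w>0$.

**Step 4: the case $w=0$.** Steps 2 and 3 of the proof of Proposition 5.1 apply unchanged to a sequence of tuples converging to $a$ with $w_1,w_{n-1}$ fixed. By a diagonal argument we may thus take $\Sigma_a$ to be a smooth limit of embedded examples with positive gaps.

If two local sheets of $\Sigma_a$ meet, they cannot cross, so they coincide by the maximum principle. Then $x\circ\sigma^k=x$ on an open set, for some $k\ge1$. Since $x\circ\sigma^k\ge x$, equality holds on the whole common domain. But at the corner $(-\frac\pi2,\psi_-)$ the two sides tend to $a_{k+1}$ and $a_1$, and $a_{k+1}>a_1$. ∎

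*Proof of Theorem 1.3.* Outside a compact set, $\Sigma_a$ consists of finitely many graphs of bounded slope and of bounded neighbourhoods of the two fold arcs. Its curvature is bounded, so its area in every ball of radius $r$ is at most $Cr^2$. Hence its entropy is finite [Whi21, Theorem 9.1], and $\Sigma_a\in\mathcal C$. Theorem 2.2(ii) gives $\lambda(\Sigma_a)=n$. The other assertions have been proved above. ∎

## 7. Uniqueness of the corkscrews

**Proposition 7.1.** *If $\Sigma\in\mathcal C$ and $K$ vanishes nowhere, then $\Sigma$ is two-winged.*

*Proof.* Let $\Sigma'$ be the complement of the discrete set $\{N=\pm\mathbf e_1\}$. On $\Sigma'$ the functions $(\theta,\psi)$ are local coordinates. We claim that each integral curve of $\partial_\theta$ exists for all $|\theta|<\pi/2$.

Otherwise one of them diverges with $|\theta|\le\theta_0<\pi/2$. By tameness it diverges along a grim reaper type wing, and its constant value of $\psi$ is the limit of $\psi$ on that wing. But far out, the part $|\theta|\le\theta_0$ of the wing is a half-strip with coordinates $(y,\theta)$. There $K\ne0$ means $\psi_y\ne0$, so $\psi$ never equals its limit. This proves the claim.

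Hence $\Sigma'\cong Z\times(-\frac\pi2,\frac\pi2)$, and the $1$-manifold $Z$ is connected. It is noncompact by Theorem 2.2(iii), so it is a line. Thus $\Sigma'$ is a disk, which forces $\Sigma'=\Sigma$, and $Z$ has two ends. ∎

From now on, $\Sigma\in\mathcal C$ is two-winged and $n=\lambda(\Sigma)\ge3$.

Order its $n$ upper sheets by $x$. By embeddedness, each grim reaper type wing joins two consecutive upper sheets, and the others continue in order to the lower sheets. The first upper sheet must belong to a grim reaper type wing, since otherwise it would close up with the first lower sheet into a separate component of $J_R$. The same holds for the last upper sheet.

After reflecting in $y$, we may therefore assume that the right wing joins the first two sheets and the left wing joins the last two. The order by $x$ then agrees with the numbering of Section 4. So $a_1\le\dots\le a_n$, and Lemma 4.3 applies.

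**Proposition 7.2.** *The tuple $a$ is admissible, the limits $\psi_\pm$ are given by* (5.1)*, and $\Lambda$ is an embedding of $\Sigma$ into $P$.*

*Proof.* Define $g^\pm$, $I$ and $P$ as in Section 5, using the limits $\psi_\pm$ from Lemma 4.3. The widths of the wings give
$$w_1|\sin\psi_-|=w_{n-1}|\sin\psi_+|=\pi .\tag{7.1}$$
So the two graphs $b=\pm\frac\pi2+sg^\pm$ over $\overline I$ have common endpoints.

On a flat arc of $J_R$, $\Lambda$ is close to a curve $C_j=\{b=(-1)^j\frac\pi2+a_j\sin\psi\}$. On the wings it tends to the common endpoints of the two graphs. In the transition zone of $B_m$ it tends to $((m-1)\pi,(-1)^m\frac\pi2)$.

Fix a regular value of $\Lambda$ lying on none of the $C_j$. For large $R$, in the complement of this point, $\Lambda(J_R)$ is homotopic to the loop that runs forwards along $b=-\frac\pi2+sg^-$ and back along $b=\frac\pi2+sg^+$. By (3.5), the number of preimages equals the winding number of this loop. That number is $1$ in $P$, it is $-1$ between the graphs where their order is reversed, and it is $0$ elsewhere.

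So the order is never reversed. Moreover, off the isolated critical points of $\psi$, the map $\Lambda$ is an injective local diffeomorphism onto a dense subset of $P$. At a critical point, at least four level arcs of $\psi$ would meet, with $b$ strictly monotone on each. Two of them would have overlapping images. Hence there is no critical point.

As $\Sigma$ is connected, so is $P$. Its width $\pi-w_j|s|$ must therefore be positive on all of $I$. With (7.1), this gives admissibility and (5.1). ∎

**Lemma 7.3.** *Let $p_k$ diverge in $\Sigma$. Suppose that $(\theta,\psi)(p_k)$ converges, and that each $\tau_m(p_k)$, defined by* (5.4)*, converges in $[-\infty,\infty]$. Then $x(p_k)$ converges to a number determined by these limits and by $a$.*

*Proof.* In the transition zone of $B_m$, Lemma 2.4 gives
$$\tau_m=u_z/u_y^2+o(1)=2\xi/E_m'(\xi)+o(1).\tag{7.2}$$
The function $2\xi/E_m'(\xi)$ is an increasing bijection of $\mathbb R$.

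**Claim.** *Given $\tau_0>0$, for $M$ and then $R$ large, $\tau_m>\tau_0$ on the flat arc following this zone counterclockwise, and $\tau_m<-\tau_0$ on the flat arc preceding it.*

The two cases are symmetric, so we prove the first. Put $\tilde\psi=\psi-(m-1)\pi$ and
$$e=\tfrac\pi2+(-1)^m(a_{m+2}s-b)=d-(a_{m+2}-x)\sin\tilde\psi .$$
Where $e>0$, the pair $(\tilde\psi/e,e)$ determines $\Lambda$. In the transition zone,
$$\frac ed\ \longrightarrow\ 1-2\xi e^{\xi^2}\int_\xi^\infty e^{-v^2}dv .$$
This limit is positive, and is less than $1$ for $\xi>0$.

Choose $M_0$ large. Far down the region $-1\le\xi\le M_0$, the function $e$ is positive and tends to $0$. The ratio $\tilde\psi/e$ is negative on the side $\xi=-1$ and exceeds $2\tau_0$ on the side $\xi=M_0$. By the Poincaré–Miranda theorem, $(\tilde\psi/e,e)$ takes every value of $[0,2\tau_0]\times(0,e_0)$ in this region, for some $e_0>0$.

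Now take $M>M_0$ large. At the start of the following flat arc, $\tau_m>\tau_0$ by (7.2). Along the arc, $d$ and $|x-a_{m+2}|$ are as small as we wish. A point of the arc with $\tau_m=\tau_0$ would thus have $(\tilde\psi/e,e)\in[0,2\tau_0]\times(0,e_0)$. This contradicts the injectivity of $\Lambda$, and proves the claim.

After passing to a subsequence, one of three cases occurs.

1. The points stay at bounded distance from $Z$. Then $\lim|\theta|<\pi/2$, and $x$ tends to the value of $g$ at the limit point of $(\theta,\psi)$.
2. The points stay in a transition zone of some $B_m$. Then $\theta\to(-1)^m\pi/2$, the limit of $\tau_m$ is finite, and $x\to E_m(\xi)$ with $\xi$ determined by (7.2).
3. For every $M$, the points eventually lie on flat arcs. Then $\theta\to\pm\pi/2$. By the claim, $\tau_m\to+\infty$ for the earlier transition zones on $J^\pm$, and $\tau_m\to-\infty$ for the later ones. These signs identify the flat arc, and hence $\lim x$.

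The given limits distinguish the three cases, and determine $\lim x$ in each. ∎

*Proof of Theorem 1.4.* Theorem 1.3 shows that (c) implies (a). If $K\equiv0$, then $\Sigma$ is a grim reaper [MSS15]. Together with Proposition 7.1, this shows that (a) implies (b).

Assume (b). By Theorem 2.2(iii) we may suppose that $n\ge3$. By Proposition 7.2, $a$ is admissible and $(\theta,\psi)$ maps $\Sigma$ into $\mathcal R$. Let $x_a$ be the solution defining $\Sigma_a$, and consider on $\Sigma$ the function
$$h=x-x_a(\theta,\psi).$$
Along a divergent sequence, $(\theta,\psi)$ tends to $\partial\mathcal R$, so the points of $\Sigma_a$ with the same $(\theta,\psi)$ also diverge. Lemma 7.3 applies to both surfaces, and gives $h\to0$ at infinity.

Suppose that $h$ has a nonzero extreme value, attained at $p$. Since $\Lambda$ is an immersion, so is $(\theta,\psi,x)$. As $dh(p)=0$, the form $dx$ is a combination of $d\theta$ and $d\psi$ at $p$. Hence $(\theta,\psi)$ are coordinates near $p$.

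In these coordinates $x$ and $x_a$ have the same gradient at $p$. So near $p$ both solve $\mathcal E_{\cos}=0$ with $D>0$, and $h$ is locally constant by the strong maximum principle. The set where the extreme value is attained is then open and closed, which contradicts $h\to0$.

Therefore $h\equiv0$, and $(\theta,\psi)$ is a local diffeomorphism. By (3.1) and (3.7), the two immersions have the same differential in these coordinates. Thus $\Sigma$ is an open subset of a translate of $\Sigma_a$ parallel to the slab. Since $\Sigma$ is complete, it is the whole translate. ∎
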